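\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\Fraisse}{Fra\"iss\'e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Homogeneous cones]{Homogeneous cones other than the Hilbert cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57N20, 54F15, 54C55, 03C30}
\keywords{Projective \Fraisse{} limit, Hilbert cube, homogeneous continuum, cone, locally contractible space, near-homeomorphism}

\begin{abstract}
We construct a homogeneous metric continuum that is homeomorphic to its own cone and is not an absolute retract. This gives a negative answer to the old question of whether the Hilbert cube is the only homogeneous compactum homeomorphic to its own cone. There are uncountably many such examples, and every contractible, locally contractible compactum is a retract of a homogeneous compactum homeomorphic to its own cone.

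The spaces are limits of generic sequences in a category generated by collapses of mapping cylinders. The same construction shows that every locally contractible continuum is a deformation retract of a homogeneous, locally contractible continuum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the work of Keller \cite{Ke}, the Hilbert cube $Q$ is homogeneous and is homeomorphic to its own cone. Whether these two properties characterize $Q$ is a question from the problem lists of infinite-dimensional topology, going back to the 1970s; see \cite[Appendix]{Ch} and \cite{We2}.

\begin{problem}
Let $X$ be a homogeneous compact metric space that is homeomorphic to its own cone. Is $X$ homeomorphic to $Q$?
\end{problem}

Such an $X$ is infinite-dimensional and contractible. It is also locally contractible, since each of its points can be moved to the vertex. In infinite dimensions these properties do not force a compactum to be an absolute retract, as Borsuk \cite{Bo} showed. His example is not homogeneous, however, and multiplying it by $Q$ does not help, since some points of the product have ANR neighborhoods and others do not. We know of no earlier example of a non-degenerate, contractible, homogeneous compact metric space other than $Q$.

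In this paper, we answer the Problem in the negative. The method comes from the work of Panagiotopoulos and Solecki \cite{PS} on the generic combinatorial simplex. They apply the projective \Fraisse{} theory of Irwin and Solecki \cite{IS} in higher dimensions by means of a category generated by one kind of elementary map, the selections. Amalgamation is checked on the generators. The limit is then identified by a domination argument, which shows that each map in a wide class can be precomposed with another one so as to land in a narrow class. We follow this plan with two changes.

First, simplicial complexes are replaced by arbitrary locally contractible continua, and the elementary maps are collapses of mapping cylinders. This keeps Borsuk's space inside the limit as a neighborhood retract. Second, our narrow class consists of the maps of the form $r\times\id_{[0,1]}$. These maps turn out to be dominating up to an arbitrarily small error. Hence the product of a generic sequence with the interval is approximately generic, and this leads to the cone structure.

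\subsection{An outline of results}

We write $I=[0,1]$. The cone and the suspension of $X$ are denoted by $CX$ and $\Sigma X$.

\begin{theorem}\label{T:main}
Let $F$ be a locally contractible continuum. There is a continuum $X$ with the following properties.
\begin{enumerate}
\item[(i)] $X$ is locally contractible and contains $F$ as a deformation retract.
\item[(ii)] $X$ is homogeneous.
\item[(iii)] $X$ is homeomorphic to $X\times I$ and to $X\times Q$.
\item[(iv)] If $F$ is contractible, then $X$ is homeomorphic to $CX$ and to $\Sigma X$.
\end{enumerate}
\end{theorem}

If $F$ is an ANR, then one can take $X=F\times Q$, by Edwards' theorem that this product is a Hilbert cube manifold; see \cite{Ch}. The new content of Theorem~\ref{T:main} is that local contractibility suffices. Our proof does not use the theory of Hilbert cube manifolds.

Contractibility and local contractibility pass to retracts, so the theorem gives the following characterization.

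\begin{corollary}
A compactum is a retract of a homogeneous compactum homeomorphic to its own cone if and only if it is contractible and locally contractible.
\end{corollary}

Applying Theorem~\ref{T:main} to variants of Borsuk's space, we obtain the answer to the Problem.

\begin{theorem}\label{T:examples}
There are uncountably many pairwise non-homeomorphic homogeneous continua $X$ such that $X$ is homeomorphic to $CX$ and to $\Sigma X$, and $X$ is not an ANR. In particular, none of them is homeomorphic to $Q$.
\end{theorem}

Ancel and Bellamy \cite{AB} proved that a homogeneous, locally conical, connected, separable metric space that is not a $1$-manifold is countable dense homogeneous and strongly $n$-homogeneous for every $n$. This applies to the continua of Theorem~\ref{T:examples}. So in each of them any point is the vertex of a cone structure and any two points are the poles of a suspension structure. That is, they are absolute cones and absolute suspensions in the sense of de Groot \cite{dG}. We make no claim on the separate problem of whether $Q$ is the only non-degenerate homogeneous compact absolute retract.

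\subsection{Organization of the paper}

Section~\ref{S:background} contains the facts from projective \Fraisse{} theory that we need. In Section~\ref{S:collapses}, we define the category of collapses and prove amalgamation for it. Section~\ref{S:domination} is the core of the argument. There, a single lemma on mapping cylinders yields both the domination theorem and the maps that we later use to move points. Theorem~\ref{T:main} is proved in Section~\ref{S:limit} and Theorem~\ref{T:examples} in Section~\ref{S:examples}.

\subsection{A review of standard notions concerning compacta}

A {\bf compactum} is a non-empty compact metrizable space, and a {\bf continuum} is a connected compactum. All maps are continuous. The letter $d$ denotes a fixed metric on the compactum at hand, as well as the uniform distance between maps into it. On $X\times I$ we use the maximum metric, and $\pr\colon X\times I\to X$ is the projection. For $h\colon A\times I\to X$ we write $h_s=h(\cdot,s)$, and we call the sets $h(\{a\}\times I)$ the {\bf tracks} of $h$.

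A set $V$ is {\bf contractible in} $U\supseteq V$ if the inclusion $V\to U$ is null-homotopic. A space is {\bf locally contractible} if each neighborhood $U$ of each point contains a neighborhood of that point which is contractible in $U$.

A map $r\colon Y\to X$ is {\bf fiberwise contractible} if there are a map $i\colon X\to Y$ with $ri=\id_X$ and a homotopy $(D_s)$ from $\id_Y$ to $ir$ with $rD_s=r$ for all $s$. Such maps are closed under composition. If $r$ is fiberwise contractible, then
\begin{equation}\label{E:preimage}
V\text{ is contractible in }U\ \Longrightarrow\ r^{-1}(V)\text{ is contractible in }r^{-1}(U).
\end{equation}
To see this, first apply $(D_s)$ and then the image under $i$ of the contraction of $V$.

A {\bf near-homeomorphism} between compacta is a uniform limit of homeomorphisms. We use two classical results, both of which can be found in \cite{vM}.

\begin{theorem}\label{T:classical}
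\begin{enumerate}
\item[(i)] (Bing) Let $\kappa\colon P\to R$ be a surjection between compacta. Assume that for every $\epsilon>0$ there is a homeomorphism $\theta$ of $P$ such that $d(\kappa\theta,\kappa)<\epsilon$ and each set $\theta(\kappa^{-1}(y))$ has diameter less than $\epsilon$. Then $\kappa$ is a near-homeomorphism.
\item[(ii)] (Brown \cite{Br}) The limit of an inverse sequence of compacta and near-homeomorphisms is homeomorphic to each term of the sequence.
\end{enumerate}
\end{theorem}

\section{Background in projective \Fraisse{} theory}\label{S:background}

Let $\mathcal D$ be a category whose objects are compacta and whose morphisms are surjections. It has {\bf projective amalgamation} if for all $r_1,r_2\in\mathcal D$ with a common codomain there are $s_1,s_2\in\mathcal D$ with $r_1s_1=r_2s_2$.

For an inverse sequence $(X_n)$ in $\mathcal D$ with limit $X$, we denote the bonding maps by $p^m_n\colon X_m\to X_n$ and the projections by $p_n\colon X\to X_n$. By compactness, for every $\epsilon>0$ and every large enough $n$ there is $\gamma>0$ such that, for all $x,y\in X$,
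\begin{equation}\label{E:scale}
d(p_nx,p_ny)<\gamma\ \Longrightarrow\ d(x,y)<\epsilon.
\end{equation}
The sequence is {\bf generic} if for every $n$ and every $r\colon Y\to X_n$ in $\mathcal D$ there are $m>n$ and $g\colon X_m\to Y$ in $\mathcal D$ with $rg=p^m_n$. It is {\bf approximately generic} if for all such $n$ and $r$, and every $\epsilon>0$, there are $m>n$ and $g\colon X_m\to Y$ in $\mathcal D$ with $d(rg,p^m_n)<\epsilon$.

The next theorem is standard. For (i), see \cite{IS,Ku}. Point (ii) is the approximate back-and-forth argument, which goes back to Mioduszewski \cite{Mi} and is developed in a \Fraisse{} setting in \cite{BK}. We include the proof.

\begin{theorem}\label{T:fraisse}
\begin{enumerate}
\item[(i)] If $\mathcal D$ is countable and has projective amalgamation, then each object of $\mathcal D$ is the first term of a generic sequence.
\item[(ii)] Let $(X_n)$ and $(Y_n)$ be approximately generic sequences in $\mathcal D$, with limits $X$, $Y$ and projections $p_n$, $q_n$. For every $u\colon X_m\to Y_n$ in $\mathcal D$ and every $\epsilon>0$ there is a homeomorphism $\theta\colon X\to Y$ with $d(q_n\theta,up_m)<\epsilon$.
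\end{enumerate}
\end{theorem}

\begin{proof}
(i) At step $m$ we treat one morphism $r\colon Y\to X_n$ with $n\le m$. We amalgamate $r$ with $p^m_n$, and we take the resulting map onto $X_m$ as $p^{m+1}_m$. Since $\mathcal D$ is countable, we can arrange that every pair $(n,r)$ is treated at some step.

(ii) Let $\epsilon_i=2^{-i-2}\epsilon$. We choose spaces $Z_i$ and morphisms $e_i\colon Z_{i+1}\to Z_i$ of $\mathcal D$, starting with $Z_0=Y_n$, $Z_1=X_m$, and $e_0=u$. The space $Z_{i+2}$ will be a later term of the sequence from which $Z_i$ was taken. We write $b_i\colon Z_{i+2}\to Z_i$ for the bonding map, and $\pi_i$ for the projection of $Y$ or $X$ onto $Z_i$.

Let $\mathcal W_i$ be the finite set of all maps $Z_i\to Z_j$, $j\le i$, obtained by composing maps among $e_0,\dots,e_{i-1},b_0,\dots,b_{i-2}$, the identity included. Given $e_i$, approximate genericity and uniform continuity provide $Z_{i+2}$ and $e_{i+1}$ with
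\begin{equation}\label{E:bf1}
d(we_ie_{i+1},wb_i)<\epsilon_i\quad\text{for all }w\in\mathcal W_i.
\end{equation}
Comparing both maps with $we_ie_{i+1}e_{i+2}$, we get $d(wb_ie_{i+2},we_ib_{i+1})<\epsilon_i+\epsilon_{i+1}$ for $w\in\mathcal W_i$. Hence, for fixed $i$, the maps $b_ib_{i+2}\cdots b_{l-2}e_l\pi_{l+1}$, where $l=i,i+2,\dots$, converge uniformly to a map $\theta_i$, and
\begin{equation}\label{E:bf2}
d(w\theta_i,we_i\pi_{i+1})\le 2\epsilon_i\quad\text{for all }w\in\mathcal W_i.
\end{equation}
We have $b_i\theta_{i+2}=\theta_i$. So the maps $\theta_i$ with $i$ even define $\theta\colon X\to Y$, and those with $i$ odd define $\theta'\colon Y\to X$. The required estimate on $\theta$ is \eqref{E:bf2} for $i=0$.

Let $j\le i$ be even, and let $w\colon Z_i\to Z_j$ be the bonding map. By \eqref{E:bf2} and \eqref{E:bf1}, consecutive maps in the list
\[
\pi_j\theta\theta'=w\theta_i\theta',\qquad we_i\pi_{i+1}\theta'=we_i\theta_{i+1},\qquad we_ie_{i+1}\pi_{i+2},\qquad wb_i\pi_{i+2}=\pi_j
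\]
are within $2\epsilon_i$ of each other. Letting $i\to\infty$ gives $\theta\theta'=\id_Y$. The same argument with odd indices gives $\theta'\theta=\id_X$.
\end{proof}

\section{The category of collapses}\label{S:collapses}

Let $X$ be a locally contractible continuum and let $A$ be a locally contractible compactum. Given maps $f\colon A\to X$ and $\lambda\colon A\to[0,\infty)$, put
\[
A_\lambda=\{(a,t)\colon a\in A,\ 0\le t\le\lambda(a)\}.
\]
The {\bf mapping cylinder of $f$ with height $\lambda$} is the compactum $M(f,\lambda)$ obtained by attaching $A_\lambda$ to $X$ along the map $(a,0)\mapsto f(a)$. We regard $X$ as a subspace of $M(f,\lambda)$, and we write $[a,t]$ for the image of $(a,t)$. Let
\[
c\colon M(f,\lambda)\to X
\]
be the retraction given by $c[a,t]=f(a)$.

\begin{definition}
An {\bf elementary collapse} is a map $Y\to X$ that is the composition of a homeomorphism $Y\to M(f,\lambda)$ with $c$, for some $A$, $f$, and $\lambda$ as above. A {\bf collapse} is a finite composition of elementary collapses. We denote by $\mathcal K$ the category of all locally contractible continua and all collapses between them.
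\end{definition}

Homeomorphisms are elementary collapses, as one sees by taking $\lambda=0$. So is $\pr\colon X\times I\to X$, since $X\times I=M(\id_X,1)$.

\begin{lemma}\label{L:basic}
Let $X$ be a locally contractible continuum and let $r\colon Y\to X$ be a collapse.
\begin{enumerate}
\item[(i)] $Y$ is a locally contractible continuum.
\item[(ii)] $r$ is fiberwise contractible.
\item[(iii)] $r\times\id\colon Y\times I\to X\times I$ is a collapse.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that $Y=M(f,\lambda)$ and $r=c$. The homotopy that fixes $X$ and is given by $D_s[a,t]=[a,(1-s)t]$ proves (ii). It also shows that $Y$ is connected.

The open set $Y\setminus X$ is homeomorphic to $\{a\colon\lambda(a)>0\}\times(0,1]$, so it is locally contractible. Now let $U$ be an open neighborhood in $Y$ of a point $x\in X$. Choose a neighborhood $V$ of $x$ in $X$ that is contractible in $U\cap X$. Then
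\[
\{y\in Y\colon c(y)\in V\text{ and }D_s(y)\in U\text{ for all }s\in I\}
\]
is a neighborhood of $x$ that is contractible in $U$. This proves (i).

For (iii), regard $\lambda$ as a function on $A\times I$ that depends only on the first variable. The assignment $([a,t],s)\mapsto[(a,s),t]$ gives an identification
\begin{equation}\label{E:product}
M(f,\lambda)\times I=M(f\times\id,\lambda),
\end{equation}
under which $c\times\id$ becomes the retraction of the mapping cylinder on the right.
\end{proof}

\begin{theorem}\label{T:amalgamation}
The category $\mathcal K$ has projective amalgamation. Moreover, given collapses $r_1\colon Y_1\to X$ and $r_2\colon Y_2\to X$ with $r_2$ elementary, there are collapses $s_1,s_2$ with $r_1s_1=r_2s_2$ and $s_1$ elementary.
\end{theorem}

\begin{proof}
Assume first that both maps are elementary, say $Y_1=M(f_1,\lambda_1)$ and $Y_2=M(f_2,\lambda_2)$. Let $W$ be the union of $Y_1$ and $Y_2$ along $X$. Then $W$ is the mapping cylinder with height $\lambda_2$ of $f_2$, viewed as a map into $Y_1$. This gives an elementary collapse $s_1\colon W\to Y_1$. Symmetrically, we get an elementary collapse $s_2\colon W\to Y_2$. Both $r_1s_1$ and $r_2s_2$ equal $r_1$ on $Y_1$ and $r_2$ on $Y_2$.

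In general, write $r_1$ and $r_2$ as compositions of $k$ and $l$ elementary collapses, and fill in a $k\times l$ grid with such squares. The side of the grid opposite to $r_2$ is a composition of $l$ elementary collapses.
\end{proof}

\section{Selections and domination}\label{S:domination}

\subsection{Collapses induced by selections}

Let $X$ be an object of $\mathcal K$, let $A$ be a locally contractible compactum, and let $h\colon A\times I\to X$ and $\lambda\colon A\to[0,\infty)$ be maps. As above, we regard $\lambda$ also as a function on $A\times I$. The space $M=M(h,\lambda)$ consists of $X$ and the points $[a,s,t]$ with $s\in I$ and $0\le t\le\lambda(a)$, where $[a,s,0]=h(a,s)$. Thus a rectangle is attached to $X$ along each track of $h$.

A {\bf selection} is a map $\varphi\colon A\to I$. It picks a vertical segment in each rectangle, and so it determines the subspace
\[
M_\varphi=X\cup\{[a,\varphi(a),t]\colon (a,t)\in A_\lambda\}.
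\]
This subspace is the mapping cylinder with height $\lambda$ of the map $a\mapsto h(a,\varphi(a))$.

Fix $k>0$. We define a retraction $\rho_{\varphi,k}\colon M\to M_\varphi$ by pushing each point obliquely toward the selected segment, until it meets that segment or the bottom of the rectangle. That is, $\rho_{\varphi,k}$ is the identity on $X$, and
\begin{equation}\label{E:rho}
\rho_{\varphi,k}[a,s,t]=[a,\ s-\sigma k\tau,\ t-\tau],
\end{equation}
where $\sigma$ is the sign of $s-\varphi(a)$ and $\tau=\min(t,|s-\varphi(a)|/k)$.

\begin{lemma}\label{L:selection}
The map $\rho_{\varphi,k}\colon M\to M_\varphi$ is an elementary collapse.
\end{lemma}

\begin{proof}
Let $A'=A\times[-1,1]\times\{-1,1\}$, which is a locally contractible compactum. Put $E_1=1$ and $E_{-1}=0$. For $a'=(a,v,\sigma)\in A'$, define
\[
\bigl(s(a'),t(a')\bigr)=
\begin{cases}
\bigl(\varphi(a),\ v\lambda(a)\bigr),&\text{if }v\ge0;\\
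\bigl(\varphi(a)+|v|(E_\sigma-\varphi(a)),\ 0\bigr),&\text{if }v\le0.
\end{cases}
\]
As $v$ varies, this point runs over the selected segment and over the part of the bottom side between $\varphi(a)$ and $E_\sigma$. Define maps $f'\colon A'\to M_\varphi$ and $\mu\colon A'\to[0,\infty)$ by
\[
f'(a')=[a,s(a'),t(a')],\qquad \mu(a')=\min\bigl(|E_\sigma-s(a')|/k,\ \lambda(a)-t(a')\bigr).
\]
Let $\Phi\colon M(f',\mu)\to M$ be the map that is the identity on $M_\varphi$ and satisfies
\[
\Phi[a',\tau]=[a,\ s(a')+\sigma k\tau,\ t(a')+\tau]\quad\text{for }0\le\tau\le\mu(a').
\]
It is well defined and continuous, and it sends points with $\tau>0$ into $M\setminus M_\varphi$.

Conversely, take $[a,s,t]\in M\setminus M_\varphi$, so that $t>0$ and $s\ne\varphi(a)$. We show that the equation $\Phi[a',\tau]=[a,s,t]$ has exactly one solution. For every $a'$ we have $t(a')=0$ or $s(a')=\varphi(a)$. So the equation forces $\sigma$ and $\tau$ to be as in \eqref{E:rho}, and it forces
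\[
\bigl(s(a'),t(a')\bigr)=(s-\sigma k\tau,\ t-\tau).
\]
Since $\lambda(a)>0$ and $\varphi(a)\neq E_\sigma$, exactly one $v$ satisfies this condition. For this $v$ we have $\tau\le\mu(a')$, because $s\in I$ and $t\le\lambda(a)$.

Thus $\Phi$ is a bijection, and hence a homeomorphism. The same computation shows that $\rho_{\varphi,k}\Phi$ is the retraction of $M(f',\mu)$ onto $M_\varphi$.
\end{proof}

\subsection{Domination by products}

The next theorem says that, among collapses onto $X\times I$, those of the form $q\times\id$ are dominating in the sense of \cite{Ku,PS}, up to a small error.

\begin{theorem}\label{T:domination}
Let $X$ be an object of $\mathcal K$, let $r\colon Y\to X\times I$ be a collapse, and let $\epsilon>0$. There are collapses $q\colon X'\to X$ and $g\colon X'\times I\to Y$ such that the maps $rg$ and $q\times\id$ have the same $X$-coordinate, and their $I$-coordinates differ by less than $\epsilon$.
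\end{theorem}

\begin{proof}
Assume first that $r$ is elementary. We can take $Y=M(f,\lambda)$, where $f=(f_0,\varphi)\colon A\to X\times I$. Let $X'=M(f_0,\lambda)$, and let $q$ be its retraction onto $X$. By \eqref{E:product}, $X'\times I$ is the space $M=M(h,\lambda)$ for $h=f_0\times\id$. Since $h(a,\varphi(a))=f(a)$, we have $M_\varphi=Y$. Choose $k>0$ with $k\max\lambda<\epsilon$, and let $g=\rho_{\varphi,k}$. This is a collapse by Lemma~\ref{L:selection}. The maps $rg$ and $q\times\id$ are the identity on $X\times I$, and
\[
(q\times\id)[a,s,t]=(f_0(a),s),\qquad rg[a,s,t]=(f_0(a),s-\sigma k\tau).
\]
Here $k\tau\le k\lambda(a)<\epsilon$, as required.

The general case is by induction on the number of elementary factors of $r$. Write $r=r_1r_2$, where $r_2\colon Y\to Y_1$ is elementary. Let $q_1\colon X_1\to X$ and $g_1\colon X_1\times I\to Y_1$ work for $r_1$ and $\epsilon/2$. By Theorem~\ref{T:amalgamation}, there are an elementary collapse $s_1\colon W\to X_1\times I$ and a collapse $s_2\colon W\to Y$ with $g_1s_1=r_2s_2$. Let $q_2\colon X'\to X_1$ and $g_2\colon X'\times I\to W$ work for $s_1$ and $\epsilon/2$. Then $q=q_1q_2$ and $g=s_2g_2$ work for $r$ and $\epsilon$, since $rg=(r_1g_1)(s_1g_2)$.
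\end{proof}

\subsection{Sliding a cylinder along a homotopy}

The mapping cylinder of a homotopy collapses onto the mapping cylinder of each of its two ends. For complexes this is a basic device of Whitehead's simple homotopy theory \cite{Wh}, and West \cite{We1} used collapses of mapping cylinders to produce homeomorphisms of Hilbert cubes. We need the following controlled forms of the device.

\begin{lemma}\label{L:slide}
Let $X$ be an object of $\mathcal K$.
\begin{enumerate}
\item[(i)] Let $h\colon X\times I\to X$ be a homotopy with $h_0=\id_X$. There are collapses $\alpha\colon W\to X\times I$ and $\beta\colon W\to X$ such that, for every $w\in W$:
\begin{itemize}
\item[---] $\pr\,\alpha(w)$ and $\beta(w)$ lie on a common track of $h$;
\item[---] if $\alpha(w)=(x,t)$ with $t\ge1/2$, then $\beta(w)=h_1(x)$.
\end{itemize}
\item[(ii)] Assume that $X$ is contractible, and let $0<\delta<1$. There are collapses $\alpha,\beta\colon W\to X\times I$ and a point $z\in X$ such that, for every $w\in W$:
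\begin{itemize}
\item[---] either $\alpha(w)$ and $\beta(w)$ both lie in $X\times[1-\delta,1]$, or they have the same $X$-coordinate and their $I$-coordinates differ by at most $\delta$;
\item[---] if $\alpha(w)\in X\times[1-\delta/2,1]$, then $\beta(w)=(z,1)$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first any object $P$ of $\mathcal K$ and any homotopy $h\colon X\times I\to P$. Let $W=M(h,1)$. The constant selections $0$ and $1$ determine the subspaces $M(h_0,1)$ and $M(h_1,1)$ of $W$. By Lemma~\ref{L:selection} with $k=2$, the maps
\[
\alpha=\rho_{0,2}\colon W\to M(h_0,1)\quad\text{and}\quad\beta'=c\circ\rho_{1,2}\colon W\to P
\]
are collapses. Both are the identity on $P$. For $w=[x,s,t]$, formula \eqref{E:rho} gives the following.
\begin{enumerate}
\item[(a)] $\beta'(w)$ lies on the track of $x$. The point $\alpha(w)$ lies on that track or equals $[x,0,t']$ for some $t'\le t$.
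\item[(b)] If $\alpha(w)=[x,0,t']$ with $t'\ge1/2$, then $t\ge(1-s)/2$. Hence $\rho_{1,2}(w)$ is of the form $[x,1,t'']$, and $\beta'(w)=h_1(x)$.
\end{enumerate}

For (i), take $P=X$ and $\beta=\beta'$. Identify $M(h_0,1)$ with $X\times I$ by $[x,0,t]\mapsto(x,t)$. The two assertions follow from (a) and (b).

For (ii), let $H$ be a homotopy from $\id_X$ to a constant map with value $z$. Take $P=X\times[0,1-\delta]$ and $h(x,s)=(H(x,s),1-\delta)$. Identify $M(h_0,1)$ with $X\times I$ by the map that is the identity on $P$ and sends $[x,0,t]$ to $(x,1-\delta+\delta t)$. Let $\beta$ be $\beta'$ followed by the homeomorphism $P\to X\times I$ given by $(x,t)\mapsto(x,t/(1-\delta))$. For $w\in P$, the second alternative in the first assertion holds. For $w\notin P$, the first alternative holds by (a). The second assertion follows from (b).
\end{proof}

\section{The generic limit---proof of Theorem~\ref{T:main}}\label{S:limit}

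\subsection{Definition of the limit}

Fix a locally contractible continuum $F$. For each object $P$ of $\mathcal K$ that occurs below, fix a countable dense subset $\mathcal H(P)$ of the space of all homotopies $h\colon P\times I\to P$ with $h_0=\id_P$, taken with the uniform metric.

We choose a countable subcategory $\mathcal D$ of $\mathcal K$ that has $F$ as an object and satisfies the following conditions for each of its objects $P$.
\begin{enumerate}
\item[(D1)] $\mathcal D$ contains $\pr\colon P\times I\to P$ and the reflection $(x,t)\mapsto(x,1-t)$ of $P\times I$. If $r\in\mathcal D$, then $r\times\id\in\mathcal D$.
\item[(D2)] Any two morphisms of $\mathcal D$ with codomain $P$ can be amalgamated in $\mathcal D$.
\item[(D3)] For every $r\colon Y\to P\times I$ in $\mathcal D$ and every rational $\epsilon>0$, $\mathcal D$ contains maps $q,g$ as in Theorem~\ref{T:domination}.
\item[(D4)] For every $h\in\mathcal H(P)$, $\mathcal D$ contains maps $\alpha,\beta$ as in Lemma~\ref{L:slide}(i).
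\item[(D5)] If $P$ is contractible, then for every rational $\delta\in(0,1)$, $\mathcal D$ contains maps $\alpha,\beta$ as in Lemma~\ref{L:slide}(ii).
\end{enumerate}
A countable subcategory gives rise to countably many such requirements, and each of them can be met in $\mathcal K$ by the results of Sections~\ref{S:collapses} and \ref{S:domination}. So $\mathcal D$ can be obtained as the union of an increasing sequence of countable subcategories.

By Theorem~\ref{T:fraisse}(i), there is a generic sequence $(X_n,p^m_n)$ in $\mathcal D$ with $X_0=F$. We show that its limit $X$, which is a continuum, satisfies Theorem~\ref{T:main}.

\begin{lemma}\label{L:productgeneric}
The sequence $(X_n\times I,\ p^m_n\times\id)$ is approximately generic in $\mathcal D$.
\end{lemma}

\begin{proof}
The sequence lies in $\mathcal D$ by (D1). Let $r\colon Y\to X_n\times I$ be in $\mathcal D$ and let $\epsilon>0$. By (D3), there are $q\colon X'\to X_n$ and $g\colon X'\times I\to Y$ in $\mathcal D$ with $d(rg,q\times\id)<\epsilon$. By genericity, there are $m>n$ and $e\colon X_m\to X'$ in $\mathcal D$ with $qe=p^m_n$. Then $g(e\times\id)$ is in $\mathcal D$, and $d(rg(e\times\id),p^m_n\times\id)<\epsilon$.
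\end{proof}

\subsection{Local contractibility}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
We check that each $p_j\colon X\to X_j$ is fiberwise contractible. By Lemma~\ref{L:basic}(ii), the map $p^{n+1}_n$ has a section $i_n$, and there is a homotopy over $X_n$ from the identity of $X_{n+1}$ to $i_np^{n+1}_n$. Iterating the sections gives sections $\iota_n\colon X_n\to X$ of $p_n$ with $\iota_n=\iota_{n+1}i_n$. So we obtain a homotopy from $\iota_{n+1}p_{n+1}$ to $\iota_np_n$ that does not change the $n$-th coordinate.

For each $n\ge j$, run this homotopy during the time interval $[2^{-n-1},2^{-n}]$, and use $\id_X$ at time $0$. The result is continuous at time $0$, since the $n$-th coordinate is unchanged during $[0,2^{-n}]$. It is a homotopy over $X_j$ from $\id_X$ to $\iota_jp_j$.

Taking $j=0$ shows that $\iota_0(F)$ is a deformation retract of $X$. The sets $p_j^{-1}(U)$, with $U\subseteq X_j$ open, form a base of $X$. So $X$ is locally contractible by \eqref{E:preimage}.
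\end{proof}

\subsection{Homogeneity}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
We first move points approximately.

\begin{claim}
For every $\epsilon>0$ there is $\delta>0$ with the following property. If $x,y\in X$ satisfy $d(x,y)<\delta$, then for every $\eta>0$ there is a homeomorphism $\theta$ of $X$ with $d(\theta,\id)<\epsilon$ and $d(\theta x,y)<\eta$.
\end{claim}

\noindent{\em Proof of Claim.}
Choose $j$ and $\gamma$ as in \eqref{E:scale} for $\epsilon$. Cover $X_j$ by open sets $V$, each of which is contractible in a set of diameter less than $\gamma/2$. Let $\delta$ be a Lebesgue number of the cover of $X$ by the sets $p_j^{-1}(V)$.

Let $x,y,\eta$ be given. Take $V$ from the cover with $p_jx,p_jy\in V$, and let $U$ be a set of diameter less than $\gamma/2$ in which $V$ is contractible. Choose $n\ge j$ and $\gamma'$ as in \eqref{E:scale} for $\eta$. Let $V'$ and $U'$ be the preimages of $V$ and $U$ in $X_n$. By \eqref{E:preimage}, there is a homotopy $H\colon V'\times I\to U'$ from the inclusion to a constant map. Following it by the reversed track of $p_ny$, we can assume that the constant is $p_ny$.

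Let $\psi\colon X_n\to I$ have compact support contained in $V'$ and satisfy $\psi(p_nx)=1$. Put $h(v,s)=H(v,s\psi(v))$ for $v\in V'$, and $h(v,s)=v$ for the remaining $v\in X_n$. Then $h_0=\id$, and
\begin{enumerate}
\item[(a)] $d(h_1(p_nx),p_ny)<\gamma'$;
\item[(b)] the image under $p^n_j$ of each track of $h$ has diameter less than $\gamma/2$.
\end{enumerate}
By compactness, these conditions persist under small perturbations of $h$. So we can replace $h$ by an element of $\mathcal H(X_n)$ that satisfies (a) and (b). Let $\alpha\colon W\to X_n\times I$ and $\beta\colon W\to X_n$ be given for it by (D4).

By genericity, there is $g\colon X_l\to X_n\times I$ in $\mathcal D$ with $\pr\,g=p^l_n$. Composing $g$ with the reflection from (D1) if necessary, we can assume that
\[
g(p_lx)=(p_nx,t)\quad\text{with }t\ge1/2.
\]
Amalgamating $g$ with $\alpha$ and using genericity again, we find $e\colon X_m\to W$ in $\mathcal D$ with $\alpha e=gp^m_l$. Let $u=\beta e\colon X_m\to X_n$. Since $\pr\,\alpha e=p^m_n$, Lemma~\ref{L:slide}(i) and (b) give
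\[
u(p_mx)=h_1(p_nx)\quad\text{and}\quad d(p^n_jup_m,p_j)<\gamma/2.
\]
By Theorem~\ref{T:fraisse}(ii), there are homeomorphisms $\theta$ of $X$ with $p_n\theta$ arbitrarily close to $up_m$. In view of (a), one of them satisfies $d(p_n\theta x,p_ny)<\gamma'$ and $d(p_j\theta,p_j)<\gamma$. The choices of $\gamma$ and $\gamma'$ now give the claim.

\smallskip

Let $D$ be a complete compatible metric on the homeomorphism group of $X$. For a homeomorphism $f$ and $i\ge0$, choose $\epsilon>0$ so that $d(\theta,\id)<\epsilon$ implies $D(\theta f,f)<2^{-i}$. Let $\delta(f,i)\le2^{-i}$ be a number given by the claim for this $\epsilon$.

Assume that $d(x,y)<\delta(\id,0)$, and put $f_0=g_0=\id$. Suppose that we have homeomorphisms $f_i,g_i$ with $d(f_ix,g_iy)<\delta(f_i,i)$. The claim gives $f_{i+1}$ with
\[
D(f_{i+1},f_i)<2^{-i}\quad\text{and}\quad d(f_{i+1}x,g_iy)<\delta(g_i,i).
\]
A second application of it gives $g_{i+1}$ with
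\[
D(g_{i+1},g_i)<2^{-i}\quad\text{and}\quad d(f_{i+1}x,g_{i+1}y)<\delta(f_{i+1},i+1).
\]
The sequences $(f_i)$ and $(g_i)$ converge to homeomorphisms $f$ and $g$ with $fx=gy$. Thus every orbit of the homeomorphism group of $X$ is open. Since $X$ is connected, there is only one orbit.
\end{proof}

\subsection{Products, cones, and suspensions}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
By Lemma~\ref{L:productgeneric}, Theorem~\ref{T:fraisse}(ii) applies to the morphism $\pr\colon X_n\times I\to X_n$. It gives homeomorphisms $\theta\colon X\times I\to X$ with $p_n\theta$ arbitrarily close to $p_n\circ\pr$. As $n$ is arbitrary, \eqref{E:scale} shows that $\pr\colon X\times I\to X$ is a near-homeomorphism. Hence so is each projection $X\times I^{k+1}\to X\times I^k$, and $X\times Q$ is homeomorphic to $X$ by Theorem~\ref{T:classical}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iv)]
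Assume that $F$ is contractible. By Lemma~\ref{L:basic}(ii), so is each $X_n$.

\begin{claim}
For every $0<\epsilon<1/2$ there is a homeomorphism $\theta$ of $X\times I$ such that
\begin{enumerate}
\item[(a)] $\theta(X\times\{1\})$ has diameter less than $\epsilon$;
\item[(b)] for every $\xi\in X\times I$, either $d(\theta\xi,\xi)<\epsilon$, or both $\xi$ and $\theta\xi$ lie in $X\times[1-\epsilon,1]$.
\end{enumerate}
\end{claim}

\noindent{\em Proof of Claim.}
Choose $n$ and $\gamma$ as in \eqref{E:scale} for $\epsilon$. Fix a rational $0<\delta<\epsilon/2$ and a number $0<\eta<\min(\gamma,\delta)/2$. Let $\alpha,\beta\colon W\to X_n\times I$ and $z\in X_n$ be given by (D5) for $\delta$. By Lemma~\ref{L:productgeneric}, there is $g\colon X_m\times I\to W$ in $\mathcal D$ with $d(\alpha g,p^m_n\times\id)<\eta$. Apply Theorem~\ref{T:fraisse}(ii) to $\beta g$, with both sequences equal to $(X_n\times I)$. We get a homeomorphism $\theta$ of $X\times I$ such that, for every $\xi\in X\times I$, the point $w=g(p_m\times\id)\xi$ satisfies
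\[
d\bigl((p_n\times\id)\xi,\ \alpha(w)\bigr)<\eta\quad\text{and}\quad d\bigl((p_n\times\id)\theta\xi,\ \beta(w)\bigr)<\eta.
\]

If $\xi\in X\times\{1\}$, then $\alpha(w)\in X_n\times[1-\delta/2,1]$, so $\beta(w)=(z,1)$. Hence $p_n\times\id$ maps $\theta(X\times\{1\})$ into the open $\eta$-ball around $(z,1)$. Since $2\eta<\min(\gamma,\epsilon)$, this gives (a).

For (b), consider the two alternatives in Lemma~\ref{L:slide}(ii). In the first one, the $I$-coordinates of $\xi$ and $\theta\xi$ exceed $1-\delta-\eta>1-\epsilon$. In the second one, their $I$-coordinates differ by less than $\delta+2\eta<\epsilon$, and their images in $X_n$ are at distance less than $2\eta<\gamma$. So $d(\theta\xi,\xi)<\epsilon$, and the claim follows.

\smallskip

Let $\kappa\colon X\times I\to CX$ be the quotient map, whose only non-degenerate fiber is $X\times\{1\}$. By (b), $d(\kappa\theta,\kappa)$ tends to $0$ with $\epsilon$. Together with (a) and Theorem~\ref{T:classical}(i), this shows that $\kappa$ is a near-homeomorphism. So $CX$ is homeomorphic to $X\times I$, and hence to $X$.

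Now let $\kappa'\colon X\times I\to\Sigma X$ be the quotient map. Given $\epsilon$, apply the claim with the two ends of $I$ interchanged to get a homeomorphism $\theta'$ that shrinks $X\times\{0\}$. Then let $\theta$ be given by the claim for some $\epsilon'<\epsilon$. The set $\theta(X\times\{1\})$ has diameter less than $\epsilon'$, and $\theta$ moves each point of $X\times\{0\}$ by less than $\epsilon'$. If $\epsilon'$ is small enough, uniform continuity of $\theta'$ implies that $\theta'\theta$ maps each of the two ends to a set of diameter less than $2\epsilon$. By (b) for $\theta$ and $\theta'$, the distance $d(\kappa'\theta'\theta,\kappa')$ tends to $0$ with $\epsilon$. So $\kappa'$ is a near-homeomorphism as well, and $\Sigma X$ is homeomorphic to $X$.
\end{proof}

\section{Borsuk's spaces---proof of Theorem~\ref{T:examples}}\label{S:examples}

We recall Borsuk's construction \cite{Bo}, allowing the dimensions to repeat. View $I^k$ as the set of points of $Q=I^{\{1,2,\dots\}}$ whose coordinates after the $k$-th vanish. Let $\bar k=(k_j)_{j\ge1}$ be a sequence of positive integers that tends to infinity. Let $S_j$ be the boundary sphere of the box $[\frac1{j+1},\frac1j]\times I^{k_j}$, and put
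\[
B(\bar k)=(\{0\}\times Q)\cup\bigcup_{j\ge1}S_j\ \subseteq\ I\times Q.
\]
This is a compactum. Below, $\check H^*$ denotes \v Cech cohomology with rational coefficients.

\begin{lemma}[Borsuk]\label{L:borsuk}
The space $B=B(\bar k)$ is locally contractible. For each $k\ge1$, the dimension of $\check H^k(B)$ is at least the number of $j$ with $k_j=k$.
\end{lemma}

\begin{proof}
Near a point $(t,x)$ with $t>0$, the space $B$ is a polyhedron. Consider a point $(0,y)$ and a neighborhood of it. We can choose $n$, and then $0<\delta<1$, so that this neighborhood contains
\[
U=\{(t,x)\in B\colon t\le\delta\text{ and }|x_i-y_i|\le\delta\text{ for }i<n\},
\]
and so that $k_j\ge n$ whenever $1/(j+1)\le\delta$. Choose $e\in\{0,1\}$ with $|y_n-e|\le1/2$. Then $V=\{(t,x)\in U\colon|x_n-e|<1\}$ is a neighborhood of $(0,y)$.

On $V$, first move $x_n$ linearly to $e$. A point of $S_j$ stays in $S_j$, because either $x_n=e$ already, or a coordinate other than $x_n$ places the point on the boundary of the box. Next move all $x_i$ with $i>n$ linearly to $0$. Points again stay in their spheres, since now $x_n=e$. Both moves preserve $\{0\}\times Q$ and take place in $U$. They end in the convex set
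\[
\{(t,x)\in I\times Q\colon t\le\delta,\ |x_i-y_i|\le\delta\text{ for }i<n,\ x_n=e,\ x_i=0\text{ for }i>n\},
\]
which is contained in $U$. So $V$ is contractible in $U$.

For the second assertion, project $B$ to $I\times I^{k_j}$. The image misses the center of the $j$-th box, so radial projection from that center gives a retraction $r_j\colon B\to S_j$. For $i\ne j$, the projection of $S_i$ lies in a closed half-space that misses the center. So $r_j$ is null-homotopic on $S_i$. It follows that the pullbacks under $r_j$ of generators of $\check H^k(S_j)$, for those $j$ with $k_j=k$, are linearly independent.
\end{proof}

We also need Wilder's finiteness theorem; see \cite[Section II.17]{Bre}. It applies here because locally contractible spaces are cohomologically locally connected.

\begin{theorem}[Wilder]\label{T:wilder}
Let $K$ and $L$ be compact subsets of a locally contractible compactum, with $K$ contained in the interior of $L$. Then the restriction map $\check H^k(L)\to\check H^k(K)$ has finite rank for every $k$.
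\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:examples}]
By Lemma~\ref{L:borsuk}, the cone $CB(\bar k)$ is a contractible, locally contractible continuum. Let $X(\bar k)$ be the continuum that Theorem~\ref{T:main} provides for it. This continuum is homogeneous, and it is homeomorphic to its cone and to its suspension.

The base of a cone is a neighborhood retract of the cone, and $CB(\bar k)$ is a retract of $X(\bar k)$. So $B(\bar k)$ is a neighborhood retract of $X(\bar k)$. If $X(\bar k)$ were an ANR, then $B(\bar k)$ would be a compact ANR, and hence homotopy dominated by a finite polyhedron. This is impossible, since $\check H^k(B(\bar k))\ne0$ for infinitely many $k$.

It remains to count the homeomorphism types. Let $X$ be any locally contractible compactum. Fix a countable base of $X$, and consider the pairs $(K,L)$ of finite unions of closures of basic sets with $K$ contained in the interior of $L$. For each such pair, let $\nu_{K,L}(k)$ be the rank of the map $\check H^k(L)\to\check H^k(K)$. It is finite by Theorem~\ref{T:wilder}. If $B$ is a compact neighborhood retract of $X$, then for one of these pairs $B\subseteq K$ and $L$ retracts onto $B$. The identity of $\check H^k(B)$ then factors through $\check H^k(L)\to\check H^k(K)$, so
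\[
\dim\check H^k(B)\le\nu_{K,L}(k)\quad\text{for all }k.
\]

Suppose that the spaces $X(\bar k)$ had only countably many homeomorphism types. Then there would be functions $\nu_1,\nu_2,\dots\colon\mathbb N\to\mathbb N$ such that for every $\bar k$ some $\nu_i$ satisfies $\dim\check H^k(B(\bar k))\le\nu_i(k)$ for all $k$. Take a sequence $\bar k$ in which each $i\ge1$ occurs exactly $\nu_i(i)+1$ times. By Lemma~\ref{L:borsuk}, we have $\dim\check H^i(B(\bar k))>\nu_i(i)$ for every $i$, a contradiction.
\end{proof}

\end{document}
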